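# Global Regularity and Convergence of the Fractional Harmonic Gradient Flow in Planar Curves and Radó Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the half-harmonic gradient flow, or Plateau flow, from $S^1$ into a smooth Jordan curve $\Gamma$. Let $\Gamma$ be any planar curve, or a graph over a convex planar curve. We prove that every initial map of finite energy gives a solution which is smooth for all positive times and converges smoothly, at an exponential rate. In degree one the limit is the solution of Plateau's problem for $\Gamma$. We assume no smallness, monotonicity or symmetry. The result holds for every curve in $\mathbb R^3$ which, up to branched covers, bounds only one minimal disc, provided this disc is immersed and strictly stable.

## 1 Introduction

This paper concerns the formation of singularities in the gradient flow of half-harmonic maps. The classical model is the harmonic map flow on a surface. Struwe [St1] showed that it has a global weak solution which is smooth apart from finitely many points, where harmonic spheres bubble off. Chang, Ding and Ye [CDY] showed that such points do occur.

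Half-harmonic maps were introduced by Da Lio and Rivière [DR1]. They are the critical points of
$$E(u)=\frac12\int_{S^1}|(-\Delta)^{1/4}u|^2\,dx$$
among maps into a closed manifold $N\subset\mathbb R^n$. They are smooth [DR2, DP], and their harmonic extensions to the unit disc $\mathbb D$ are branched minimal discs with boundary on $N$ [MiS, DMR]. If $\pi$ is the nearest point projection to $N$, the gradient flow of $E$ is
$$u_t+T(u)=0,\qquad T(u):=d\pi(u)(-\Delta)^{1/2}u.\tag{1.1}$$
Weak solutions for homogeneous targets were constructed in [SSW]. Wettstein proved uniqueness, regularity and subconvergence for small energy, first for spheres [W1] and then for general targets [W2]. He began the bubbling analysis in [W3].

When $N$ is a Jordan curve $\Gamma$, the energy $E$ is the Douglas functional. Struwe [St2] proposed (1.1) as a gradient flow for Plateau's problem and named it the Plateau flow; see [RSW] for other domains. The following is known.

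**Theorem 1.1** ([St2, Theorems 1.1 and 1.2], [Wr]). *Let $\Gamma\subset\mathbb R^n$ be a smooth Jordan curve and $u_0\in H^{1/2}(S^1;\Gamma)$. Then (1.1) has a unique global weak solution with non-increasing energy and initial value $u_0$. For $t>0$ it is smooth away from finitely many points of space-time. If $u_0$ is smooth, the solution stays smooth until energy concentrates.*

This leaves open whether bubbles form. Struwe [St2] asked about blow-up in finite time. For maps from $\mathbb R$ to the round circle, Sire, Wei and Zheng [SWZ] constructed blow-up in infinite time and conjectured that there is none in finite time. The recent paper [Nu] lists the finite-time question as open even for the round circle as target.

We answer the question, at finite and at infinite time, for the classical curves on which Plateau's problem has a unique solution. A smooth Jordan curve $\Gamma\subset\mathbb R^3$ satisfies **condition (U)** if there is a smooth conformal harmonic immersion $Q:\overline{\mathbb D}\to\mathbb R^3$, mapping $\partial\mathbb D$ diffeomorphically onto $\Gamma$, with the following properties.

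- **(U1)** $Q$ is strictly stable. That is, if $\mathbf N$ is its unit normal, then $\Delta h_0+|\nabla\mathbf N|^2h_0=0$ has a smooth solution $h_0>0$ on $\overline{\mathbb D}$.
- **(U2)** Every non-constant half-harmonic map $S^1\to\Gamma$ equals $Q\circ B$ or $Q\circ\bar B$ for a finite Blaschke product $B$.

**Proposition 1.2.** *Every smooth planar Jordan curve satisfies (U). So does every Radó curve, by which we mean the graph of a smooth function over the boundary of a smooth bounded convex domain in $\mathbb R^2$.*

Our main result is the following.

**Theorem 1.3.** *Let $\Gamma$ satisfy (U), and let $u_0\in H^{1/2}(S^1;\Gamma)$ have degree $d$. Then the solution of (1.1) is smooth on $(0,\infty)\times S^1$, and it converges exponentially in every $C^j(S^1)$ as $t\to\infty$. The limit is a point if $d=0$. Otherwise it is $Q\circ B$ for $d>0$, or $Q\circ\bar B$ for $d<0$, where $B$ is a Blaschke product of degree $|d|$.*

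Thus the flow carries every map of degree one, however folded, to a conformal parametrisation of the minimal disc. For a planar curve this is a Riemann map. We do not treat curves which bound several minimal discs, and we do not decide whether monotonicity is preserved.

The strategy is as follows. Near a singular time, we divide out all bubbles and let the remaining background map evolve by (1.1). We then show that the difference of the two solutions travels a distance in $L^2$ which is much smaller than the $L^2$-norm of the largest bubble. That bubble therefore cannot collapse. There are three ingredients:

1. a sharp $H^1$-description of almost half-harmonic maps near arbitrary bubble trees, with bubbles of both orientations;
2. a one-sided energy inequality, which says that bubbles of opposite orientation attract;
3. a low-frequency bound for the radiation emitted by the bubbles.

The use of a gradient inequality to bound the length of a trajectory goes back to Łojasiewicz and Simon [Si]. The last ingredient enters through Nash's interpolation argument [Na]. The first is in the spirit of the estimates of Topping [To] and Waldron [Wa] for almost harmonic maps between two-spheres. For the round circle, non-degeneracy of Blaschke products in every degree is due to Deng, Sun and Wei [DSW].

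Section 2 collects notation and elementary estimates. Sections 3.1 to 3.3 establish the three ingredients. Regularity is proved in Section 3.4 and convergence in Section 3.5. The appendices contain a smoothing estimate, two lemmas on bubbles, and the proof of Proposition 1.2.

## 2 Preliminaries

### 2.1 The Fractional Laplacian

We identify $S^1$ with $\mathbb R/2\pi\mathbb Z$ and write $|x-x'|$ for $|e^{ix}-e^{ix'}|$. Set $|D|=(-\Delta)^{1/2}$, so that
$$|D|f(x)=\frac1\pi\,P.V.\!\int\frac{f(x)-f(x')}{|x-x'|^2}dx'.$$
We also set
$$\mathcal G(f_1,f_2)(x)=\frac1\pi\int\frac{(f_1(x)-f_1(x'))(f_2(x)-f_2(x'))}{|x-x'|^2}dx'.$$
Up to a constant, $\mathcal G(f_1,f_2)$ is the product $d_{1/2}f_1\cdot d_{1/2}f_2$ used in [W1]. We have $\int\mathcal G(f,\bar f)=4E(f)$ and
$$|D|(f_1f_2)=f_1|D|f_2+f_2|D|f_1-\mathcal G(f_1,f_2).\tag{2.1}$$
If $M$ denotes the maximal function, then
$$\frac{|f(x)-f(x')|}{|x-x'|}\lesssim\min\big\{Mf'(x),\ Mf'(x'),\ \|f'\|_2|x-x'|^{-1/2}\big\}.\tag{2.2}$$
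Splitting the integral at $|x-x'|=r$ gives $\mathcal G(f,\bar f)\lesssim r(Mf')^2+r^{-1}\|f\|_{BMO}^2$. Hence
$$\mathcal G(f,\bar f)\lesssim\|f\|_{BMO}\,Mf'.\tag{2.3}$$
For unimodular $\chi$, put $\mathcal H\chi=\operatorname{Im}(\bar\chi|D|\chi)$. Taylor expansion in $\chi(x')\bar\chi(x)$ gives
$$|D|\chi^l=il\chi^l\,\mathcal H\chi+O\big(l^2\mathcal G(\chi,\bar\chi)\big),\qquad l\in\mathbb Z.\tag{2.4}$$

### 2.2 Function Spaces

Let $\|f\|_W=\sum|\hat f(\xi)|$ and $\|f\|_{PM}=\sup|\hat f(\xi)|$. Then $W$ is an algebra, and it acts on $PM$ by multiplication.

Fix a scale $0<L\le1$ and put $N_j=2^j/L$. Let $\Delta_0$ project onto the frequencies $|\xi|\le N_0$, and let $\Delta_j$ project onto $N_{j-1}<|\xi|\le N_j$. Define
$$\|f\|_X=\sup_jN_j^{-1/2}\|\Delta_jf\|_2,\qquad\|\zeta\|_Y=\sum_jN_j^{1/2}\|\Delta_j\zeta\|_2.$$
After rescaling by $L$, these are the Besov spaces $B^{-1/2}_{2,\infty}$ and $B^{1/2}_{2,1}$, and $X$ is dual to $Y$.

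**Lemma 2.1.** *The following hold uniformly in $L$.*

*(a) $\|f\|_X\lesssim\|f\|_{PM}\lesssim\|f\|_1$ and $\|\zeta\|_W\lesssim\|\zeta\|_Y\lesssim L^{-1/2}\|\zeta\|_2+\|\zeta\|_2^{1/2}\|\zeta'\|_2^{1/2}$.*

*(b) Multiplication by $\zeta$ has norm $\lesssim\min\{\|\zeta\|_Y,\ \|\zeta\|_\infty+L^{1/2}\|\zeta'\|_2\}$ on $X$ and on $Y$.*

*(c) The commutator $[|D|,\zeta]$ has norm $\lesssim\|\zeta'\|_Y$ on $L^2$ and on $X$.*

*(d) $E(f)\lesssim N^2\|f\|_X^2+N^{-1}\|f'\|_2^2$ for every $N\ge1/L$.*

*Proof.* Parts (a) and (d) follow by splitting frequencies. For (b), recall that $B^{1/2}_{2,1}$ is an algebra and equals $(L^2,H^1)_{1/2,1}$, see [Tr], and use duality. For (c), we have $||\xi|-|\eta||\le|\xi-\eta|$. So the Fourier coefficients of $[|D|,\zeta]f$ are dominated by $|\widehat{\zeta'}|*|\hat f|$. All the norms involved depend only on the moduli of Fourier coefficients, so (a) and (b) apply. ∎

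### 2.3 Rational Maps

For $a\in\mathbb D$ put $\lambda_a=1-|a|$ and
$$b_a(x)=\frac{|a|}a\,\frac{a-e^{ix}}{1-\bar ae^{ix}}\quad(\text{with } b_0=e^{ix}),\qquad e_a(x)=\frac{\sqrt{1-|a|^2}}{1-\bar ae^{ix}}.$$
There is a unimodular constant $c$ with
$$b_a(x)-b_a(x')=c\,(e^{ix}-e^{ix'})\,e_a(x)e_a(x').\tag{2.5}$$
Moreover $|b_a'|=|e_a|^2$, $\|e_a\|_2^2=2\pi$ and $\|e_a\|_{4/3}\lesssim\lambda_a^{1/4}$. We also have $|b_a-1|\lesssim\lambda_a^{1/2}|e_a|$ and $\|b_a-1\|_{PM}\le2\lambda_a$. Lemma 2.1(a) with $L=1$ gives $\|b_a^l\|_W\lesssim|l|$ for $l\ne0$.

A *rational map of order $k$* is a product $R=B_+\bar B_-$, where $B_\pm=\prod_{a\in\mathcal Z_\pm}b_a$ and the two lists $\mathcal Z_\pm$ have $k$ entries in total. We call these entries the zeros of $R$. Constants may depend on a bound for $k$. Define
$$\Lambda=\sum_a|e_a|^2,\qquad\lambda(R)=\sum_a\lambda_a,\qquad\mu(a,a')=\frac{(1-|a|^2)(1-|a'|^2)}{|1-\bar aa'|^2}.$$
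The interaction of opposite zeros is measured by
$$I_a=\lambda_a^{-1/2}\sum_{a'}\mu(a,a'),\qquad I=\sum_aI_a,$$
where $a'$ runs through the list which does not contain $a$. The bounds above give
$$\|R-1\|_2^2+\|R-1\|_{PM}\lesssim\lambda(R).\tag{2.6}$$
We shall expand differences of products by the telescoping sum
$$\prod_jf_j(x)-\prod_jf_j(x')=\sum_j\prod_{i<j}f_i(x')\,\big(f_j(x)-f_j(x')\big)\prod_{i>j}f_i(x).\tag{2.7}$$

**Lemma 2.2.** *Let $l\ne0$. Expand both differences in $\mathcal G(B_+^l,\bar B_-^l)$ by (2.7), in any order of the factors. Let $G_{a,a'}$ collect the terms in which the differences fall on $b_a$ and $b_{a'}$. Then*
$$\|G_{a,a'}\|_{PM}\lesssim|l|^C\mu(a,a'),\qquad|G_{a,a'}|\lesssim|l|^C\mu(a,a')\big(\lambda_a^{-1/2}|e_a|+\lambda_{a'}^{-1/2}|e_{a'}|\big).$$

*Proof.* By conjugation we may take $l>0$. By (2.5), each of the $l^2$ terms has the form $\theta_1e_a\bar e_{a'}\int\theta_2e_a\bar e_{a'}$, with $\|\theta_i\|_W\lesssim l^C$. Summing a geometric series gives $\|e_a\bar e_{a'}\|_{PM}\le\mu(a,a')^{1/2}$. This proves the first bound. For the second, the inequality $|1-\bar aa'|\le|1-\bar ae^{ix}|+|1-\bar a'e^{ix}|$ gives
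$$|e_ae_{a'}|\lesssim\mu(a,a')^{1/2}\big(\lambda_a^{-1/2}|e_a|+\lambda_{a'}^{-1/2}|e_{a'}|\big).\qquad∎$$

## 3 The Fractional Harmonic Flow with Values in $\Gamma$

From now on $\Gamma$ satisfies (U). We shall prove the main result in the following form.

**Theorem 3.1.** *For smooth initial data, the solution of (1.1) is smooth for all times. It converges exponentially in every $C^j$ to a half-harmonic map.*

This implies Theorem 1.3. By Theorem 1.1 the weak solution is smooth for small $t>0$. Its energy does not increase, so $u(t)\to u_0$ in $H^{1/2}$, and $u(t)$ has degree $d$. We restart the flow at such a time, and (U2) identifies the limit.

### 3.1 The Equation Relative to a Background Map

For $|\zeta|=1$ write
$$Q(\zeta)=\sum c_l\zeta^l,\qquad\tau(\zeta)=\sum il\,c_l\zeta^l,\qquad\nu(\zeta)=\sum|l|\,c_l\zeta^l.$$
The coefficients $c_l$ decay rapidly. The vectors $\tau$ and $\nu$ are the tangent and the outer conormal of the disc. Thus $\tau\cdot\nu=0$ and $g:=|\tau|^2=|\nu|^2>0$. Put $\tau^*=\tau/g$, and let $A=E(Q)$ be the area of $Q$. A dot denotes differentiation with respect to $\arg\zeta$.

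For $u=Q(v)$ with $v$ unimodular, the flow reads
$$v_t=-iv\,\mathcal V(v),\qquad\mathcal V(v)=\tau^*(v)\cdot|D|Q(v).$$

We compare two smooth maps $u=Q(v)$ and $\Phi=Q(\varphi)$ of energy at most $E_0$. We always assume that
$$L^{1/2}\|\varphi'\|_2\le C_0.$$
Constants may depend on $\Gamma$, $E_0$ and $C_0$. Set
$$w=v\bar\varphi,\quad f=\operatorname{Im}w,\quad\rho=\|w-1\|_2^2,\quad\omega=\|\varphi'\|_Y,\quad\delta=\rho^{1/2}\|T(u)-T(\Phi)\|_2+\omega\rho.$$
By Lemma 2.1(b), smooth functions of $\varphi$ are bounded multipliers on $X$ and $Y$. In particular $\||D|\Phi\|_Y\lesssim\omega$. Since $w^l-1=ilf+O(l^2|w-1|^2)$, we have
$$\|u-\Phi\|_2^2\approx\rho,\qquad\|u-\Phi\|_X\lesssim\|f\|_X+\rho.$$

We freeze the background by defining
$$\mathcal F=\sum c_l\varphi^l|D|w^l,\qquad\mathcal T_\varphi(w)=\tau^*(v)\cdot\mathcal F.$$
Then $|D|(u-\Phi)=\mathcal F+\mathcal C$, where $\mathcal C=\sum c_l[|D|,\varphi^l](w^l-1)$. Lemma 2.1(c) gives
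$$\|\mathcal C\|_2\lesssim\omega\rho^{1/2},\qquad\mathcal C=[|D|,\tau(\varphi)]f+O_X(\omega\rho).\tag{3.1}$$
Here $O_X(\cdot)$ denotes a bound for the $X$-norm. We have
$$\mathcal V(v)-\mathcal V(\varphi)=\mathcal T_\varphi(w)+\tau^*(v)\cdot\mathcal C+(\tau^*(v)-\tau^*(\varphi))\cdot|D|\Phi.\tag{3.2}$$
The last two terms have $L^2$-norm $\lesssim\omega\rho^{1/2}$. Since $T(u)=\mathcal V(v)\tau(v)$, it follows that
$$\rho^{1/2}\big(\|\mathcal V(v)-\mathcal V(\varphi)\|_2+\|\mathcal T_\varphi(w)\|_2\big)\lesssim\delta.\tag{3.3}$$
Estimating the quadratic terms of (3.2) in $L^1$, we also find
$$\mathcal V(v)-\mathcal V(\varphi)=\mathcal T_\varphi(w)+\mathcal B_\varphi f+O_X(\omega\rho),\tag{3.4}$$
where
$$\mathcal B_\varphi f=\tau^*(\varphi)\cdot[|D|,\tau(\varphi)]f+f\,\dot\tau^*(\varphi)\cdot|D|\Phi.$$
The operator $\mathcal B_\varphi$ has norm $\lesssim\omega$ on $X$ and on $L^2$. The linearisation of $\mathcal V$ at $\varphi$ is $|D|+\mathcal B_\varphi$.

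Now suppose that $w=R\chi$ with $R$ rational. By (2.1) we have $|D|R^l=|l|\Lambda R^l-\mathcal G(B_+^l,\bar B_-^l)$. Using (2.1) again, together with (2.4), we obtain
$$\mathcal F=\Lambda\nu(v)+\tau(v)\mathcal H\chi-\mathcal J-\mathcal K+O(\mathcal G(\chi,\bar\chi)),\tag{3.5}$$
where
$$\mathcal J=\sum c_l(\varphi\chi)^l\mathcal G(B_+^l,\bar B_-^l),\qquad\mathcal K=\sum c_l\varphi^l\mathcal G(R^l,\chi^l).$$
The large term $\Lambda\nu(v)$ is normal to $\Gamma$. Therefore
$$\mathcal T_\varphi(w)=\mathcal H\chi-\tau^*(v)\cdot(\mathcal J+\mathcal K)+O(\mathcal G(\chi,\bar\chi)).\tag{3.6}$$
Lemma 2.2, (2.5) and (2.2) give
$$|\mathcal J|\lesssim\sum_aI_a|e_a|,\qquad|\mathcal K(x)|\lesssim\sum_a|e_a(x)|\int|e_a(x')|\frac{|\chi(x)-\chi(x')|}{|x-x'|}dx'\lesssim\|\chi'\|_2\sum_a|e_a(x)|.\tag{3.7}$$
The last bound in (2.2) and the Hardy–Littlewood–Sobolev inequality also give
$$\|\mathcal K\|_1\lesssim\|\chi'\|_2\sum_a\|e_a\|_{4/3}^2\lesssim\lambda(R)^{1/2}\|\chi'\|_2.\tag{3.8}$$

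### 3.2 Almost Half-Harmonic Maps

**Proposition 3.2.** *There is $\delta_0>0$ with the following property. If $\delta\le\delta_0$, then $w=Re^{i\psi}$, where $R$ is rational of order $k\le E_0/A$, the function $\psi$ is real and periodic, and*
$$\lambda(R)+\|\psi\|_2^2\lesssim\rho,\qquad\|\psi\|_\infty\lesssim1,\qquad\rho^{1/2}\big(\|\psi'\|_2+I\big)\lesssim\delta.\tag{3.9}$$
*Moreover, $E(u-\Phi)-kA\to0$ uniformly as $\delta\to0$.*

*Proof.* The case $\rho=0$ is trivial. For (3.9), it suffices to show that any sequence with $\delta_n\to0$ has a subsequence along which such decompositions exist with bounded constants. We pass to subsequences freely.

**Step 1: Extraction of bubbles.** A *frame* is a sequence $(x_n,r_n)$ with $r_n\to0$, or else the unit frame $(0,1)$. In a frame we use the variable $y=(x-x_n)/r_n$. Two frames are equivalent if $|\log(r_n/r_n')|+|x_n-x_n'|/r_n$ stays bounded.

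In any frame, $w_n$ converges weakly in $H^{1/2}_{loc}$ and almost everywhere. Suppose the limit is not constant. Then $r_n\lesssim\rho_n$ by the definition of $\rho_n$. Hence $r_n\omega_n\to0$, so $\varphi_n$ tends to a constant and $r_nT(u_n)\to0$ in $L^2_{loc}(dy)$. By Lemma B.1 and (U2), the limit of $w_n$ is a constant multiple of $B$ or $\bar B$. Here $B$ is a Blaschke product of some degree $d\ge1$, on the upper half-plane or, in the unit frame, on the disc.

Such a frame carries at least the energy $dA$ of $u_n$. Inequivalent frames use disjoint regions of the double integral for $E(u_n)$, so these energies add up.

Given finitely many inequivalent frames of this kind, we build $R_n$ as follows. Each zero $z$ of $B$ gives the zero $a=e^{i(x_n+r_nz)}$; in the unit frame we take $a=z$. We put $a$ in $\mathcal Z_+$ or $\mathcal Z_-$ according to the orientation. In its own frame $b_a\to(y-z)/(y-\bar z)$, and in every inequivalent frame $b_a$ has a constant limit. So $\chi_n=w_n\bar R_n$ has constant limits in the chosen frames.

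If $\|\chi_n\|_{BMO}\not\to0$, there is a new frame in which $w_n$ has a non-constant limit, and we add it to the list. The process stops with order $k\le E_0/A$. We then have
$$\|\chi_n\|_{BMO}\to0,\qquad\lambda(R_n)\lesssim\rho_n,$$
and $\mu(a,a')\to0$ for zeros from different frames.

**Step 2: Normalisation.** In each chosen frame write $B=\mathsf P/\mathsf P^*$. Here $\mathsf P$ is monic of degree $d$ with zeros in the upper half-plane, and $\mathsf P^*(y)=\overline{\mathsf P(\bar y)}$. In the unit frame we first apply a Cayley transform. Choose distinct points $y_0,\dots,y_{2d}$ at which $w_n$ converges, avoiding the limit positions of smaller frames.

A non-zero variation of the coefficients of $\mathsf P$ changes $\arg B$ by $q/|\mathsf P|^2$, where $q\ne0$ is a real polynomial of degree less than $2d$. Such a function takes each value at most $2d$ times. So the $2d$ differences $\arg B(y_i)-\arg B(y_0)$ are local coordinates for the $2d$ real coefficients.

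Now vary the coefficients in all frames at once. The corresponding differences for $R_n$ depend continuously on them. They converge uniformly to these coordinates, up to sign. By Brouwer degree we can change the coefficients by $o(1)$ so that, in each frame,
$$\chi_n(y_0)=\dots=\chi_n(y_{2d}).\tag{3.10}$$
The conclusions of Step 1 persist.

**Step 3: The linearised limit.** We claim that
$$\sigma_n:=\|\chi_n'\|_2+I\lesssim\|\mathcal T_{\varphi_n}(w_n)\|_2.$$
Suppose instead that $\|\mathcal T_{\varphi_n}(w_n)\|_2=o(\sigma_n)$. Fix one of the chosen frames. After reflecting $x$ if necessary, its zeros lie in $\mathcal Z_+$. The functions
$$Z_n=\frac{\chi_n/\chi_n(y_0)-1}{i\sigma_nr_n^{1/2}}$$
satisfy $\|Z_n'\|_{L^2(dy)}\le1$. They converge locally uniformly to a function $Z$ which vanishes at $y_0,\dots,y_{2d}$. We shall show that
$$Z=0,\qquad I_a=o(\sigma_n)\ \text{ for the zeros $a$ of this frame.}\tag{3.11}$$

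If $\sigma_nr_n^{1/2}$ is bounded below, this is clear, because $\chi_n$ has a constant limit and $I_a=o(r_n^{-1/2})$. So let $\sigma_nr_n^{1/2}\to0$. Then $\chi_n$ tends locally uniformly to a constant and $Z$ is real. Also $v_n\to v_*=pB$ almost everywhere, for some $|p|=1$.

Multiply (3.6) by $r_n^{1/2}/\sigma_n$. All terms are then bounded in $L^2(dy)$. Call a term *negligible* if, after this multiplication, it tends to zero in $L^1_{loc}(dy)$. The left side is negligible, and so is $\mathcal G(\chi,\bar\chi)$ by (2.3). So is $\sigma_n|e_a|$ for every zero $a$ of another frame. The term $\mathcal H\chi$ converges weakly to $|D|Z$.

*The term $\mathcal K$.* Write $B_+=B_nB^\circ$, where $B_n$ collects the zeros of our frame. Expand the difference of $R^l$ by (2.7), with the factors of $B_n$ first. Terms from other zeros are negligible by (3.7). In the remaining term, (2.2) permits dominated convergence. Hence $\mathcal K$ has the limit $\mathcal G(\tau(v_*),Z)$.

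*The term $\mathcal J$.* Write $B_-=B^\flat B^\sharp$. The zeros $a'$ of $B^\sharp$ satisfy $|e^{ix_n}-a'|=O(r_n)$, and those of $B^\flat$ satisfy $|e^{ix_n}-a'|/r_n\to\infty$. Let $a$ be a zero of our frame.

- For $a'$ in $B^\sharp$ we have $\lambda_{a'}=o(r_n)$. Hence $r_n^{-1/2}\mu(a,a')=o(I_{a'})=o(\sigma_n)$.
- For $a'$ in $B^\flat$ we have $\mu(a,a')\approx r_n|e_{a'}(x_n)|^2$.

Put $\beta_n=|\partial_xB^\flat(x_n)|$. Then $I_a$ is comparable to $r_n^{1/2}\beta_n$, up to $o(\sigma_n)$. In particular we may set $\beta=\lim r_n^{1/2}\beta_n/\sigma_n$. In the unit frame $B^\flat=1$ and $\beta=0$.

Apply Lemma 2.2 with the factors of $B_n$ and of $B^\flat$ first. Up to negligible terms, it lets us replace $\mathcal G(B_+^l,\bar B_-^l)$ by
$$(B^\circ\overline{B^\sharp})^l\,\mathcal G\big(B_n^l,(B^\flat)^{-l}\big).$$
Let $l>0$. The integrand of the last expression extends meromorphically in $x'$, with $|x-x'|^2$ read as $4\sin^2\frac{x-x'}2$. It decays as $\operatorname{Im}x'\to-\infty$, and its only poles in the lower half-plane are those of $B_n$. So we may integrate over a clockwise contour around these poles which is fixed in the frame.

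On bounded complex sets of the frame, the logarithmic derivative of $B^\flat$ is $i\beta_n(1+o(1))$. Also $r_n\beta_n\to0$. Since $B(\infty)=1$, we get
$$(B^\flat)^l\,\mathcal G\big(B_n^l,(B^\flat)^{-l}\big)=\frac{-il\beta_n}\pi\oint\frac{B^l(y)-B^l(y')}{y-y'}dy'+o(\beta_n)=2l\beta_n(B^l-1)+o(\beta_n).$$
Negative $l$ follow by conjugation. Summing over $l$, we see that $\mathcal J$ has the limit $2\beta(\nu(v_*)-\nu(p))$.

The limit of (3.6) is therefore
$$|D|Z-\tau^*(v_*)\cdot\mathcal G(\tau(v_*),Z)+2\beta\,\tau^*(v_*)\cdot\nu(p)=0.\tag{3.12}$$
In the unit frame we transfer this equation to the line by conformal covariance. Lemma B.2 gives $\beta=0$ and $Z=q/|\mathsf P|^2$ with $\deg q\le2d$. Since $Z$ has $2d+1$ zeros, (3.11) follows.

By (3.11) we have $I=o(\sigma_n)$, and hence $\|\mathcal J\|_2=o(\sigma_n)$. Next, write each summand of the bound (3.7) for $\mathcal K$ in the frame of $a$, and divide it by $\sigma_n$. It is then at most
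$$\frac C{1+|y|}\int\frac{|Z_n(y)-Z_n(y')|}{(1+|y'|)\,|y-y'|}dy',$$
with the distance of the rescaled circle. By (2.2), this integral is bounded and tends to zero for each $y$. So $\|\mathcal K\|_2=o(\sigma_n)$. Now (3.6) and (2.3) give $\|\mathcal H\chi_n\|_2=o(\sigma_n)$, and (2.4) gives $\|\chi_n'\|_2=o(\sigma_n)$. This contradiction proves the claim.

**Step 4: Conclusion.** By (3.3) we have $\rho^{1/2}(\|\chi'\|_2+I)\lesssim\delta$, and (2.6) gives $\|\chi-1\|_2^2\lesssim\rho$. So the oscillation of $\chi$ is at most $C(\|\chi-1\|_2\|\chi'\|_2)^{1/2}\lesssim\delta^{1/2}$. Thus $\chi=e^{i\psi}$ with $|\psi|\lesssim|\chi-1|$, which proves (3.9).

Finally, take any sequence of such decompositions with $\delta\to0$. By (3.1), (3.5), (3.7) and (3.9),
$$2E(u-\Phi)=\int\Lambda\,\nu(v)\cdot(Q(v)-Q(\varphi))\,dx+O(\delta).$$
Group the zeros into inequivalent frames. Opposite zeros have $\mu\lesssim\delta$, so each frame has a single orientation. In each frame $\psi$ and $\varphi$ tend to constants. By dominated convergence, a frame with $d$ zeros contributes
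$$d\int_0^{2\pi}\nu\cdot(Q-\text{const})=2dA.\qquad∎$$

The next lemma controls the low frequencies.

**Lemma 3.3.** *(a) Suppose (3.9) holds. Then $\|f-\psi\|_X\lesssim\rho$. For every unimodular $\tilde\varphi$ with $L^{1/2}\|\tilde\varphi'\|_2\le C_0$, we have*
$$\rho^{1/2}\|\mathcal T_{\tilde\varphi}(w)\|_2+\|\mathcal T_{\tilde\varphi}(w)-|D|\psi\|_X\lesssim\delta.$$

*(b) If $u$ and $\Phi$ both solve (1.1), then at every time, whatever the size of $\delta$,*
$$f_t+|D|f+\mathcal B_\varphi f=|D|h+F,\qquad\|h\|_X\lesssim\rho,\quad\|F\|_X\lesssim\delta.\tag{3.13}$$

*Proof.* (a) We have $f-\psi=\operatorname{Im}R+O(|R-1|^2+\psi^2)$, so (2.6) gives the first bound. The $L^2$-bound follows from (3.6), (3.7) and (2.3).

For the $X$-bound, we go through the terms of (3.6) with $\chi=e^{i\psi}$. We have $\mathcal H\chi=|D|\psi+O(\mathcal G(\psi,\psi))$. Both $\mathcal G(\psi,\psi)$ and $\mathcal G(\chi,\bar\chi)$ have $L^1$-norm $\lesssim\|\psi\|_2\|\psi'\|_2\lesssim\delta$. By (3.8), $\|\mathcal K\|_1\lesssim\delta$.

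In the term with $\mathcal J$, replacing $\tau^*(\tilde\varphi w)$ by $\tau^*(\tilde\varphi)$ costs $C\rho^{1/2}I\lesssim\delta$ in $L^1$. By Lemma 2.1(a) and (3.9), $\|\chi^l\|_W\lesssim|l|$. So Lemma 2.2 and Lemma 2.1(b) give
$$\|\tau^*(\tilde\varphi)\cdot\mathcal J\|_X\lesssim\sum\mu(a,a')\lesssim\rho^{1/2}I\lesssim\delta.$$

(b) We have $f_t=-\operatorname{Re}w\,(\mathcal V(v)-\mathcal V(\varphi))$. By (3.3) and (3.4),
$$f_t=-\mathcal T_\varphi(w)-\mathcal B_\varphi f+O_X(\delta).$$
If $\delta\le\delta_0$, apply (a) with $h=f-\psi$. If $\delta>\delta_0$, take $h=0$. Indeed, (2.4) and the energy bound give
$$\mathcal T_\varphi(w)=\mathcal Hw+O_{L^1}(1),\qquad|D|f=\operatorname{Re}w\,\mathcal Hw+O_{L^1}(1).$$
Hence $\|\mathcal T_\varphi(w)-|D|f\|_1\lesssim1+\rho^{1/2}\|\mathcal T_\varphi(w)\|_2\lesssim\delta$. ∎

### 3.3 The Energy Inequality

No interaction term appears in the following bounds, because the interaction of opposite bubbles has a favourable sign.

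**Lemma 3.4.** *Let $R$ be rational of order $k$, and let $\psi$ be real and periodic.*

*(a) $E(Q(Re^{i\psi}))\le kA+CE(\psi)$.*

*(b) Let $w=Re^{i\psi}$, with $\|\psi\|_\infty\lesssim1$ and $\lambda(R)+\|\psi\|_2^2+\|\psi\|_X\lesssim m$. Suppose that $C_1m\le r\le L$ for a sufficiently large $C_1$, and that $\omega r\lesssim1$. Then*
$$E(u-\Phi)\le kA+C\big(E(\psi)+\omega m+m^2/r^2\big).$$

*Proof.* We construct extensions and use the Dirichlet principle. The map
$$\tilde Q(\theta,\gamma)=Q(e^{i\theta-|\gamma|})$$
is Lipschitz. It is conformal off $\gamma=0$, with factor $\tilde g=|\tilde Q_\theta|^2\lesssim e^{-2|\gamma|}$. The function $G(\theta,\gamma)=\int_0^\gamma\tilde g(\theta,\gamma')\,d\gamma'$ satisfies
$$|G|+|G_\theta|\lesssim\min(1,|\gamma|),\qquad\int_0^{2\pi}G(\theta,\pm\infty)\,d\theta=\pm A.$$

Extend $R=B_+/B_-$ meromorphically to $\mathbb D$, using the coordinate $z=x+iy$ for the point $e^{iz}$. Write $R=e^{i\alpha-\gamma}$. Let $\Psi$ be the harmonic extension of $\psi$, and put $\tilde\alpha=\alpha+\Psi$. The Cauchy–Riemann equations for $\alpha+i\gamma$ give the Bogomolny identity
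$$\tfrac12\big(|\nabla\tilde\alpha|^2+|\nabla\gamma|^2\big)\,dx\,dy=d\tilde\alpha\wedge d\gamma+\tfrac12|\nabla\Psi|^2\,dx\,dy.\tag{3.14}$$

(a) Use the extension $\tilde Q(\tilde\alpha,\gamma)$. Its energy density is $\tilde g$ times (3.14), and
$$\tilde g\,d\tilde\alpha\wedge d\gamma=-d\big(G(\tilde\alpha,\gamma)\,d\tilde\alpha\big).$$
The form $G\,d\tilde\alpha$ vanishes on the boundary. By Stokes' theorem, each zero and each pole of the meromorphic function $R$ contributes $A$, counted with multiplicity. This proves (a).

(b) Write $\varphi=e^{i\phi(x)}$ locally. Let $\eta(y)$ be a cutoff which equals $1$ for $y\le r$ and $0$ for $y\ge2r$. Use the extension
$$V=\eta\,\big[\tilde Q(\tilde\alpha+\phi,\gamma)-\tilde Q(\phi,0)\big].$$
Put
$$\mathsf d=\min(1,|R-1|)+|\Psi|,\qquad\mathsf w=\omega\mathbf 1_{y\le2r}+r^{-1}\mathbf 1_{r\le y\le2r}.$$
Since $\tilde Q_\theta$ is Lipschitz and $\min(1,|\gamma|)\lesssim\mathsf d$, we have
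$$\nabla V=\eta\big(\tilde Q_\theta\nabla\tilde\alpha+\tilde Q_\gamma\nabla\gamma\big)+O(\mathsf d\,\mathsf w),$$
$$\eta^2\tilde g\,d\tilde\alpha\wedge d\gamma=-d\big(\eta^2G(\tilde\alpha+\phi,\gamma)\,d\tilde\alpha\big)+O(\mathsf d\,\mathsf w|\nabla\tilde\alpha|).$$
Arguing as in (a), and using $|\nabla\gamma|=|\nabla\alpha|$, we obtain
$$E(u-\Phi)\le kA+CE(\psi)+C\iint\big(\mathsf d\,\mathsf w|\nabla\alpha|+\mathsf d^2\mathsf w^2\big).$$

It remains to bound the integral. Write $a=e^{iz_a}$. For $y\le2r$ we have
$$\min(1,|R-1|)\lesssim\sum_a\frac{\lambda_a}{|z-\bar z_a|},\qquad|\nabla\alpha|\lesssim\sum_a\frac{\lambda_a}{|z-z_a||z-\bar z_a|}.$$
Together with the hypotheses on $\psi$, this gives
$$\|\mathsf d(\cdot,y)\|_2\lesssim m(m+y)^{-1/2},\qquad\|\mathsf d(\cdot,y)\|_\infty\lesssim m(m+y)^{-1}.$$
On $\{y\le2r\}$ we conclude that
$$\|\mathsf d\|_3\lesssim m^{2/3},\qquad\|\nabla\alpha\|_{3/2}\lesssim m^{1/3},\qquad\|\mathsf d\|_2^2\lesssim m^2\log(r/m).$$
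On $\{r\le y\le2r\}$ the same three quantities are bounded by $Cmr^{-1/3}$, $Cmr^{-2/3}$ and $Cm^2$. Finally, $\omega m\log(r/m)\lesssim\omega r\lesssim1$. So Hölder's inequality bounds the integral by $C(\omega m+m^2/r^2)$. ∎

### 3.4 Regularity

**Proposition 3.5.** *A smooth solution of (1.1) does not blow up in finite time.*

*Proof.* Suppose the maximal time $T_*$ is finite. Since $u_t\in L^2$, the maps $u(t)$ converge in $L^2$ and weakly in $H^{1/2}$ to some $u_*=Q(v_*)$.

**Step 1: Removing the bubbles.** Choose $t_n\to T_*$ such that $L=T_*-t_n$ satisfies $L\|u_t(t_n)\|_2^2\to0$. Below we omit the index $n$, and $o(1)$ refers to $n\to\infty$. By Cauchy–Schwarz, $\|u(t_n)-u_*\|_2^2=o(L)$.

Let $\tilde\varphi$ be the mollification of $v_*$ at scale $L$, projected to the unit circle. This is well defined, and $\tilde\varphi\to v_*$ in $H^{1/2}$ [W1, Section 3.3.3]. Because $v_*\in H^{1/2}$,
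$$\|\tilde\varphi-v_*\|_2=o(L^{1/2}),\qquad\|\tilde\varphi'\|_2=o(L^{-1/2}),\qquad\|\tilde\varphi''\|_2=o(L^{-3/2}).$$
So the pair $u(t_n)$, $Q(\tilde\varphi)$ has $\rho=o(L)$, $\omega=o(1/L)$ and $\delta\to0$. Proposition 3.2 gives $v(t_n)=R_n\tilde\varphi e^{i\psi}$, with
$$\lambda(R_n)+\|\psi\|_2^2=o(L),\qquad\|\psi'\|_2=o(L^{-1/2}).$$
Opposite zeros of $R_n$ have $\mu\to0$. Also $E(u(t_n)-Q(\tilde\varphi))\to\lim_{t\to T_*}E(u(t))-E(u_*)$. Hence the order $k$ of $R_n$ is eventually constant, and
$$\lim_{t\to T_*}E(u(t))=E(u_*)+kA.$$

Use the time $s=t-t_n$. Let $\Phi=Q(\varphi)$ solve (1.1) with $\varphi(0)=\tilde\varphi e^{i\psi}$. Then $\Phi(0)\to u_*$ in $H^{1/2}$, and $\kappa:=\|\Phi'(0)\|_2$ satisfies $\kappa^2L\to0$. By Lemma A.1, $\Phi$ is smooth on $[0,2L]$. For $s\le L$ it satisfies
$$\|\Phi'\|_2\lesssim\kappa,\qquad\omega+\|\Phi_t\|_Y\lesssim\kappa s^{-1/2},\qquad\|\Phi_{tt}\|_Y\lesssim\kappa s^{-3/2}.\tag{3.15}$$
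If $k=0$, then $u=\Phi$ extends past $T_*$. So $k\ge1$.

With $s_*=L$, define
$$\mathcal D(s)=\int_s^{s_*}\|u_t-\Phi_t\|_2^2,\qquad\mathcal P=\int_0^{s_*}\|u_t-\Phi_t\|_2,\qquad m=\lambda(R_n)+\mathcal P^2.$$
Then $\mathcal D(0)\to0$ and $m=o(L)$. Also $\rho(s)\lesssim m$ for all $s$, by (2.6). Our aim is to prove that $\mathcal P^2=o(m)$.

**Step 2: Low frequencies.** Apply Duhamel's formula for $\partial_t+|D|$ to each block $\Delta_j$ of (3.13). The term $|D|h$ contributes at most $CmN_j^{1/2}$. For $j\ge1$ this follows from decay at rate $N_j/2$, and for $j=0$ from $sN_0\le1$. Hence
$$\|f(s)\|_X\lesssim\|f(0)\|_X+m+\int_0^s\big(\delta+\omega\|f\|_X\big).$$
We have $\|f(0)\|_X\lesssim m$ by (2.6). Also $\int\omega\lesssim1$ and $\int\delta\lesssim m^{1/2}\mathcal P+m\lesssim m$. Gronwall's lemma gives
$$\|f(s)\|_X+\|u(s)-\Phi(s)\|_X\lesssim m.\tag{3.16}$$

**Step 3: Relative energy.** We have
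$$\|u_t-\Phi_t\|_2^2=\|u_t\|_2^2-\|\Phi_t\|_2^2-2\langle u_t-\Phi_t,\Phi_t\rangle.$$
Integrating by parts in time gives
$$\mathcal D(s)=-\Big[E(u)-E(\Phi)+2\langle u-\Phi,\Phi_t\rangle\Big]_s^{s_*}+2\int_s^{s_*}\langle u-\Phi,\Phi_{tt}\rangle.\tag{3.17}$$
By (3.16),
$$E(u)-E(\Phi)=E(u-\Phi)+\langle u-\Phi,|D|\Phi\rangle=E(u-\Phi)+O(\omega m).$$
As $s\to s_*$, the energy $E(u-\Phi)$ tends to $kA+E(u_*-\Phi(s_*))\ge kA$. So (3.15) and (3.16) yield
$$\mathcal D(s)\le E(u(s)-\Phi(s))-kA+Cm\kappa s^{-1/2}.\tag{3.18}$$
Both solutions dissipate only $o(1)$ energy, so $E(u)-E(\Phi)=kA+o(1)$ throughout. For $s\ge m$ we have $\omega m\lesssim\kappa m^{1/2}\to0$. Therefore $E(u-\Phi)=kA+o(1)$, uniformly for such $s$.

**Step 4: Decay of the dissipation.** Let $C_1m\le s\le L/2$. Choose a time in $[s,2s]$ at which $\|u_t-\Phi_t\|_2^2\le\mathcal D(s)/s$. At this time
$$\delta^2\lesssim\mathcal D(0)+\kappa^2m=o(1),$$
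so Proposition 3.2 gives $w=Re^{i\psi}$. The order of $R$ is $k$, by Step 3. By (3.9), Lemma 3.3(a) and (3.16),
$$\|\psi\|_X\lesssim m,\qquad\|\psi'\|_2^2\lesssim\mathcal D(s)/s+\omega^2m.$$
Apply (3.18), then Lemma 3.4(b) with $r=s$, and then Lemma 2.1(d) with $N$ a large fixed multiple of $1/s$. We obtain
$$\mathcal D(2s)\le\tfrac18\mathcal D(s)+C\big(m^2s^{-2}+m\kappa s^{-1/2}\big).$$
Since $\mathcal D\le1$, induction over dyadic times gives
$$\mathcal D(s)\lesssim m^2s^{-2}+m\kappa s^{-1/2}\qquad\text{for }C_1m\le s\le L.\tag{3.19}$$
Now use Cauchy–Schwarz on $[0,C_2m]$ and on the dyadic intervals after it. For $C_2\ge C_1$ and $s_0\le L$, this gives
$$\int_0^{s_0}\|u_t-\Phi_t\|_2\lesssim m^{1/2}\Big((C_2\mathcal D(0))^{1/2}+C_2^{-1/2}+(\kappa^2s_0)^{1/4}\Big).\tag{3.20}$$
Take $s_0=L$, let $n\to\infty$, and then let $C_2\to\infty$. We get $\mathcal P^2=o(m)$, that is, $\mathcal P^2=o(\lambda(R_n))$.

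**Step 5: The largest bubble survives.** Consider the frame of a zero $a$ of $R_n$ for which $\lambda_a$ is largest. It contains no zero of the opposite orientation, so $R_n$ has a non-constant limit there. Since $\kappa^2\lambda_a\to0$, both $\Phi(0)$ and $\Phi(s_*)$ have constant limits in this frame. So does the fixed $H^{1/2}$-map $u_*$.

Thus $u(t_n)-\Phi(0)$ has a non-constant limit, while $u_*-\Phi(s_*)$ has a constant limit. But their distance in $L^2(dy)$ is at most $C\lambda_a^{-1/2}\mathcal P\to0$. This is a contradiction. ∎

### 3.5 Convergence

From now on $L=1$. Apply Proposition 3.2 and Lemma 3.4(a) with $\varphi=1$. If $\|T(u)\|_2$ is small, then $v=Re^{i\psi}$ with $R$ of some order $k$, and
$$\|\psi'\|_2+I\lesssim\|T(u)\|_2,\qquad E(u)\le kA+C\|T(u)\|_2^2.\tag{3.21}$$
Also $E(u)-kA\to0$ as $\|T(u)\|_2\to0$, and clearly $k\ge|\deg u|$.

Every smooth solution is global, and $\|u_t\|_2\to0$ along some sequence of times. So $E(u(t))$ decreases to $k_0A$, for an integer $k_0\ge|\deg u|$. In particular, every smooth map into $\Gamma$ satisfies
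$$E(u)\ge|\deg u|\,A.\tag{3.22}$$
Once $E(u)-k_0A\le A/4$, (3.21) gives $E(u)-k_0A\le C\|u_t\|_2^2$. This inequality is trivial when $\|u_t\|_2$ is not small. Hence $E(u(t))-k_0A$ decays exponentially, and
$$\int_t^\infty\|u_t\|_2\lesssim\big(E(u(t))-k_0A\big)^{1/2}.\tag{3.23}$$
So $u(t)$ converges in $L^2$. It remains to exclude bubbles at infinite time.

**Lemma 3.6.** *Let $Q(\varphi_\infty)$ be half-harmonic, and let the smooth maps $\varphi_n(0)$ converge to $\varphi_\infty$ in $H^1$. Then the solutions $\Phi_n=Q(\varphi_n)$ are bounded in $H^1$, uniformly in $s\ge0$. There are half-harmonic maps $Q(\varphi_n^*)$, with $\varphi_n^*\to\varphi_\infty$ smoothly, and $c>0$ such that the following holds. For all $j$ and $s_0>0$, and for large $n$,*
$$\varphi_n(s)=\varphi_n^*e^{i\xi(s)},\qquad\|\xi(s)\|_{H^j}+\|\Phi_t\|_{H^j}+\|\Phi_{tt}\|_{H^j}\le o(1)e^{-cs}\qquad(s\ge s_0).$$

*Proof.* By (U2), $Q(\varphi_\infty)$ attains equality in (3.22). So (3.23) holds from $s=0$ on, and its right side is $o(1)e^{-cs}$. Hence $\Phi_n(s)\to Q(\varphi_\infty)$ in $L^2$, uniformly in $s$. The energies converge uniformly too. So the convergence holds in $H^{1/2}$, and thus in $BMO$.

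The normal part of $|D|\Phi$ is $O(\mathcal G(\Phi,\Phi))$. Applying (2.3) to $\Phi-Q(\varphi_\infty)$ therefore gives $\|\Phi'\|_2\le2\|\Phi_t\|_2+C$. The set of times with $\|\Phi_t\|_2>1$ has measure $o(1)$. So Lemma A.1 gives the uniform $H^1$-bound, and uniform bounds on all derivatives for $s\ge s_0$.

Interpolating with (3.23) bounds $\xi$. The bounds for $\Phi_t$ and $\Phi_{tt}$ then follow from the equation. ∎

*Proof of Theorem 3.1.* Choose $t_n\to\infty$ with $\|u_t(t_n)\|_2\to0$, and decompose $v(t_n)$ as in (3.21). We may assume that all zeros converge in $\overline{\mathbb D}$. Let $R_n$ collect the factors whose zeros tend to $\partial\mathbb D$, and let $k$ be its order.

The remaining zeros have a single orientation, because $I\to0$. Along a subsequence, $\varphi(0):=v(t_n)\bar R_n$ therefore converges in $H^1$ to a map $\varphi_\infty$. The map $Q(\varphi_\infty)$ is half-harmonic, with energy $(k_0-k)A$, and it is the $L^2$-limit of $u(t)$. If $k=0$, Lemma 3.6 applies to $u$ itself and proves the theorem.

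Suppose that $k\ge1$. We repeat the proof of Proposition 3.5 with $s_*=\infty$, $L=1$ and a fixed constant $\kappa$. The background $\Phi$ is given by Lemma 3.6. By (3.23), $m\to0$. After decreasing $c$, we also have $\mathcal D(s)\le o(1)e^{-2cs}$.

*Low frequencies.* We claim that
$$\|f(s)\|_X+\|u(s)-\Phi(s)\|_X\lesssim(1+s)m.\tag{3.24}$$
The operator $\mathcal A=|D|+\mathcal B_{\varphi^*}$ is the Hessian of $E$ at $Q(\varphi^*)$ with respect to $L^2(g(\varphi^*)dx)$. It is self-adjoint with domain $H^1$, and it is non-negative by (3.22). By real interpolation and duality, its dyadic spectral blocks define a norm which is equivalent to that of $X$, uniformly in $n$.

We now argue as in Step 2, with $\mathcal A$ in place of $|D|$. Write $|D|h=\mathcal Ah-\mathcal B_{\varphi^*}h$. The terms with $h$ and $F$ contribute at most $C(1+s)m$. The operator $\mathcal B_\varphi-\mathcal B_{\varphi^*}$ has norm $\lesssim s^{-1/2}e^{-cs}$ on $X$, which is integrable. Gronwall's lemma gives (3.24).

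*Short times.* As $s\to\infty$ we have $E(u)-E(\Phi)\to kA$. Insert (3.24) and Lemma 3.6 into (3.17). This shows that (3.18) holds for $s\le1$, and that for each fixed $s_0\in(0,1/2)$,
$$\mathcal D(s)\le E(u(s))-E(\Phi(s))-kA+o(m)e^{-cs/2}\qquad(s\ge s_0).\tag{3.25}$$
Step 4 applies unchanged on $[0,1]$. So (3.19) and (3.20) give
$$\int_0^{2s_0}\|u_t-\Phi_t\|_2\le m^{1/2}\big(o(1)+Cs_0^{1/4}\big),\qquad\mathcal D(s_0)\le C(s_0)m.\tag{3.26}$$

*Long times.* In this part, constants may depend on $s_0$. Let $s\ge2s_0$. Choose a time in $[s-s_0,s]$ at which $\|u_t-\Phi_t\|_2^2\le\mathcal D(s_0)/s_0\lesssim m$. There $\delta\lesssim m$ and $E(u-\Phi)=kA+o(1)$. So $w=Re^{i\psi}$ with $R$ of order $k$, and
$$\|\psi'\|_2^2\lesssim m,\qquad\|\psi\|_X\lesssim(1+s)m.$$
Lemma 2.1(d) with $N=m^{-1/3}$ gives $E(\psi)\lesssim(1+s)^2m^{4/3}$.

Up to a constant factor, $\varphi^*R$ is rational of order $k_0$. So Lemma 3.4(a) yields
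$$E(Q(\varphi^*w))-E(Q(\varphi^*))\le kA+C(1+s)^2m^{4/3}.$$
To pass from $\varphi^*$ to $\varphi$, put $\varphi_\theta=\varphi^*e^{i\theta\xi}$ for $0\le\theta\le1$. Then
$$\frac d{d\theta}\Big(E(Q(\varphi_\theta w))-E(Q(\varphi_\theta))\Big)=\int\xi\,\Big((g\mathcal V)(\varphi_\theta w)-(g\mathcal V)(\varphi_\theta)\Big)\,dx.$$
By (3.2), (3.4), Lemma 3.3(a) and (3.24), the last bracket equals $g(\varphi_\theta)|D|\psi+O_X((1+s)m)$. So the derivative is at most $C\|\xi\|_{H^2}(1+s)m$ in absolute value. Now (3.25) and Lemma 3.6 give
$$\mathcal D(s)\lesssim(1+s)^2m^{4/3}+o(m)e^{-cs/2}.$$
Use this bound for $s\le c^{-1}\log(1/m)$, and use $\mathcal D(s)\le e^{-2cs}$ afterwards. Summing over unit intervals, we find
$$\int_{2s_0}^\infty\|u_t-\Phi_t\|_2\lesssim m^{2/3}\log^2(1/m)+o(m^{1/2})=o(m^{1/2}).$$

Combine this with (3.26), let $n\to\infty$, and then let $s_0\to0$. We get $\mathcal P^2=o(m)$. Step 5, with $u_*=Q(\varphi_\infty)$ and $\Phi(s_*)=Q(\varphi^*)$, now gives a contradiction. Hence $k=0$. ∎

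## Appendix A: Smoothing from $H^1$

**Lemma A.1.** *Let $\Phi(0)$ be smooth, with $\|\Phi'(0)\|_2\le\kappa$. Then the solution of (1.1) is smooth on $[0,c\kappa^{-2}]$, and there*
$$\|\partial_x^j\Phi(s)\|_2\le C_j\kappa s^{1-j}\qquad(j\ge1).$$
*If $L\le c\kappa^{-2}$, then (3.15) holds for $s\le L$.*

*Proof.* Write $P=d\pi(\Phi)$ and $\Phi_j=\partial_x^j\Phi$. Then
$$\frac12\frac d{dt}\|\Phi_j\|_2^2+\|\Phi\|_{\dot H^{j+1/2}}^2=\langle|D|\Phi_j,(1-P)\Phi_j\rangle-\langle[\partial_x^j,P]|D|\Phi,\Phi_j\rangle.$$
Differentiating $(1-P)\Phi_1=0$ expresses $(1-P)\Phi_j$ through products of lower derivatives. So the right side is bounded by terms $C\|\Phi_j\|_2\|F_1\cdots F_l\|_2$ with $l\ge2$. Each $F_i$ is a derivative of $\Phi$ or its Hilbert transform, and the orders add up to $j+1$.

Estimate each $F_i$ in $L^{2l}$ by Sobolev's inequality, and interpolate. Such a term is then at most
$$C\|\Phi_1\|_2^{\,l+1-\theta}\|\Phi\|_{\dot H^{j+1/2}}^{\theta},\qquad\theta=2-\frac{l-1}{2j-1}<2.$$
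Young's inequality gives
$$\frac d{dt}\|\Phi_j\|_2^2+\|\Phi\|_{\dot H^{j+1/2}}^2\le C\|\Phi_1\|_2^{4j}.$$
For $j=1$ this yields $\|\Phi_1\|_2\le2\kappa$ up to time $c\kappa^{-2}$. So energy cannot concentrate, and the solution stays smooth by Theorem 1.1.

For $j\ge2$, the function $y=\|\Phi_j\|_2^2$ satisfies
$$\|\Phi\|_{\dot H^{j+1/2}}^2\gtrsim y\,(y/\kappa^2)^{1/(2j-2)}.$$
The resulting differential inequality gives $y\lesssim\kappa^2s^{2-2j}$. Finally, (3.15) follows from Lemma 2.1(a),(b) and the equation. ∎

## Appendix B: Two Lemmas on Bubbles

**Lemma B.1.** *Let $u_n:S^1\to\Gamma$ be smooth with bounded energy. Suppose that, in some frame, $u_n\to u_*$ weakly in $H^{1/2}_{loc}$ and almost everywhere, and $r_nT(u_n)\to0$ in $L^2_{loc}(dy)$. Then $u_*$ is half-harmonic. After a Cayley transform if $r_n\to0$, it is a smooth half-harmonic map on $S^1$.*

*Proof.* Let $\mathbf t$ be the unit tangent of $\Gamma$. Test the tension with $\zeta\,\mathbf t(u_n)$, where $\zeta\in C_c^\infty$, and symmetrise the double integral. The part which contains $\zeta(y)-\zeta(y')$ converges, by weak convergence. The other part contains
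$$\big(\mathbf t(u_n(y))-\mathbf t(u_n(y'))\big)\cdot\big(u_n(y)-u_n(y')\big)=O\big(|u_n(y)-u_n(y')|^3\big).$$
It converges away from the diagonal.

Given $\varepsilon>0$, the weak limit of the measures $\mathcal G(u_n,u_n)\,dy$ has only finitely many atoms of mass at least $\varepsilon$. Let the support of $\zeta$ avoid them. Cover a thin diagonal strip by squares $J\times J$, and use the scale-invariant embedding $\dot H^{1/2}(J)\subset\dot W^{1/3,3}(J)$. It shows that the strip contributes at most $C\varepsilon^{1/2}\|\zeta\|_\infty$. So $u_*$ satisfies the weak equation up to this error.

Points have zero $H^{1/2}$-capacity, so the same holds for all $\zeta$. Now let $\varepsilon\to0$. The point at infinity is removable for the same reason. Finally, weakly half-harmonic maps are smooth [DR2, DP]. ∎

**Lemma B.2.** *Let $B=\mathsf P/\mathsf P^*$ have degree $d\ge1$ on the upper half-plane, and let $v_*=pB$ with $|p|=1$. Suppose that $\beta\in\mathbb R$ and a real function $Z$ with $Z'\in L^2(\mathbb R)$ satisfy (3.12). Then $\beta=0$, and $Z=q/|\mathsf P|^2$ for a real polynomial $q$ of degree at most $2d$.*

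*Proof.* Use the coordinate $z=z_1+iz_2$, and put $U=Q\circ v_*$. Let $V$ be the Poisson extension of $Z\tau(v_*)$, minus $2\beta z_2\nu(p)$. We have $|Z|\lesssim1+|z_1|^{1/2}$ and $B'=O((1+|z|)^{-2})$, so $(Z\tau(v_*))'\in L^2$. Hence $\partial V-i\beta\nu(p)$ lies in the Hardy space $H^2$.

On the real line we have $\partial_1U=|B'|\tau$ and $\partial_2U=-|B'|\nu$. We also have $|D|\tau(v_*)=|B'|\dot\nu$ and $\tau\cdot\dot\nu=-\dot\tau\cdot\nu$. So by (2.1), equation (3.12) becomes
$$\tau\cdot\partial_2V=Z|B'|\,\dot\tau\cdot\nu,\qquad\text{that is,}\qquad\partial_1U\cdot\partial_2V+\partial_2U\cdot\partial_1V=0.$$
Thus the Hardy function $\partial U\cdot\partial V$ has real boundary values, so it vanishes. Dividing by $v_*'$ gives
$$(\partial Q)(v_*)\cdot\partial V=0.\tag{B.1}$$
Let $z\to i\infty$. Since $\partial Q(p)\cdot\nu(p)\ne0$, we get $\beta=0$. Hence $|V|\lesssim1+|z|^{1/2}$.

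On a minimal surface, $\bar\partial\mathbf N$ is a multiple of $\partial Q$, and $\Delta\mathbf N=-|\nabla\mathbf N|^2\mathbf N$. So by (B.1), the function $V_\perp=V\cdot\mathbf N(v_*)$ solves
$$\Delta V_\perp+|\nabla(\mathbf N\circ v_*)|^2V_\perp=0,\qquad V_\perp=0\ \text{ on }\mathbb R.$$
It grows sublinearly, and its Laplacian is $O((1+|z|)^{-7/2})$. It therefore equals the Green potential of its Laplacian, and so it is bounded.

By (U1), $V_\perp/h_0(v_*)$ is a bounded solution of $\operatorname{div}(h_0(v_*)^2\nabla\,\cdot\,)=0$ with zero boundary values. Testing with this solution times the square of a logarithmic cutoff shows that it vanishes.

So $V$ is tangent to the surface, and we may write $V=2\operatorname{Re}(\xi\,(\partial Q)(v_*))$. Since $\partial Q\cdot\partial Q=0$, equation (B.1) says that $\xi$ is holomorphic. On $\mathbb R$ we have $\xi=iv_*Z$.

By reflection, $Z$ extends to a meromorphic function on $\mathbb C$ such that $\mathsf P\mathsf P^*Z$ is entire. It grows at most like $|z|^{1/2}$. Hence $\mathsf P\mathsf P^*Z$ is a polynomial of degree at most $2d$. ∎

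## Appendix C: Proof of Proposition 1.2

Let $U$ be the harmonic extension of a non-constant half-harmonic map into $\Gamma$. It is smooth and weakly conformal, with isolated branch points. In both cases below, $Q$ is an embedding, and for (U2) it suffices to show that $U(\overline{\mathbb D})\subset Q(\overline{\mathbb D})$. Indeed, $Q^{-1}\circ U$ is then holomorphic or antiholomorphic, and it preserves the unit circle. So it is a finite Blaschke product or the conjugate of one.

*Planar curves.* Let $Q$ be a Riemann map onto the domain $\Omega$ bounded by $\Gamma$. It is a diffeomorphism up to the boundary, and (U1) holds with $h_0=1$. The map $U$ is holomorphic or antiholomorphic. Its boundary values do not wind around any point outside $\overline\Omega$. By the argument principle, its image lies in $\overline\Omega$.

*Radó curves.* Let $\Omega$ be the convex domain. The minimal surface equation with the given boundary values has a solution $\mathsf f\in C^\infty(\overline\Omega)$, by [GT, Theorem 14.14] and Schauder theory. Let $Q$ parametrise its graph conformally, with $\mathbf N$ pointing upwards. Then (U1) holds with $h_0=\mathbf N\cdot(0,0,1)$.

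By the convex hull property, $U$ takes values in $\overline\Omega\times\mathbb R$. The function $\mathsf F(p)=p_3-\mathsf f(p_1,p_2)$ has minimal level sets. So the trace of $D^2\mathsf F$ over their tangent planes vanishes. Its trace over any other plane $\Pi$ is therefore bounded by $C|d\mathsf F|_\Pi|$. Since $U$ is harmonic and conformal, this gives
$$|\Delta(\mathsf F\circ U)|\le C|\nabla U|\,|\nabla(\mathsf F\circ U)|.$$
The function $\mathsf F\circ U$ vanishes on the boundary, so it vanishes identically by the maximum principle. ∎

## References

[CDY] K.-C. Chang, W.-Y. Ding, R. Ye, *Finite-time blow-up of the heat flow of harmonic maps from surfaces*, J. Differential Geom. 36 (1992).

[DMR] F. Da Lio, L. Martinazzi, T. Rivière, *Blow-up analysis of a nonlocal Liouville-type equation*, Anal. PDE 8 (2015).

[DP] F. Da Lio, A. Pigati, *Free boundary minimal surfaces: a nonlocal approach*, Ann. Sc. Norm. Super. Pisa 20 (2020).

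[DR1] F. Da Lio, T. Rivière, *Three-term commutator estimates and the regularity of 1/2-harmonic maps into spheres*, Anal. PDE 4 (2011).

[DR2] F. Da Lio, T. Rivière, *Sub-criticality of non-local Schrödinger systems with antisymmetric potentials and applications to half-harmonic maps*, Adv. Math. 227 (2011).

[DSW] B. Deng, L. Sun, J. Wei, *Non-degeneracy and quantitative stability of half-harmonic maps from $\mathbb R$ to $\mathbb S$*, arXiv:2107.08521.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[MiS] V. Millot, Y. Sire, *On a fractional Ginzburg–Landau equation and 1/2-harmonic maps into spheres*, Arch. Ration. Mech. Anal. 215 (2015).

[Na] J. Nash, *Continuity of solutions of parabolic and elliptic equations*, Amer. J. Math. 80 (1958).

[Nu] *Numerical analysis of a Fourier-spectral thresholding scheme for the half-harmonic map heat flow*, arXiv:2612.06873.

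[RSW] M. Rupflin, M. Struwe, C. Wright, *Flowing to free boundary minimal surfaces*, arXiv:2605.19574.

[SSW] A. Schikorra, Y. Sire, C. Wang, *Weak solutions of geometric flows associated to integro-differential harmonic maps*, Manuscripta Math. 153 (2017).

[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[SWZ] Y. Sire, J. Wei, Y. Zheng, *Infinite time blow-up for half-harmonic map flow from $\mathbb R$ into $\mathbb S^1$*, Amer. J. Math. 143 (2021).

[St1] M. Struwe, *On the evolution of harmonic mappings of Riemannian surfaces*, Comment. Math. Helv. 60 (1985).

[St2] M. Struwe, *Plateau flow or the heat flow for half-harmonic maps*, Anal. PDE 17 (2024); theorem numbers as in arXiv:2202.02083.

[To] P. Topping, *Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow*, Ann. of Math. 159 (2004).

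[Tr] H. Triebel, *Theory of Function Spaces*, Birkhäuser, 1983.

[Wa] A. Waldron, *Łojasiewicz inequalities for maps of the 2-sphere*, arXiv:2312.16686.

[W1] J. Wettstein, *Uniqueness and regularity of the fractional harmonic gradient flow in $S^{n-1}$*, arXiv:2105.05025.

[W2] J. Wettstein, *Existence, uniqueness and regularity of the fractional harmonic gradient flow in general target manifolds*, arXiv:2109.11458.

[W3] J. Wettstein, *Half-harmonic gradient flow: aspects of a non-local geometric PDE*, Math. Eng. 5 (2023).

[Wr] C. Wright, *Uniqueness of weak solutions of the Plateau flow*, Calc. Var. Partial Differential Equations 63 (2024), no. 152.
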